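\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Weyl bound for factorable squarefree twists of $GL(2)$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a holomorphic or Maass Hecke cusp form $f$ of level one, and let $\chi$ be any primitive character of squarefree conductor $q$. We obtain two bounds.
\begin{enumerate}
\item If $q$ has a divisor between $q^{1/5}$ and $q^{1/3}$, then
\[
L\left(f\otimes\chi,\tfrac12\right)\ll_{f,\eps}q^{1/3+\eps}.
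\]
The hypothesis holds whenever $q$ has no prime factor above $q^{2/5}$, and it holds for more than three fifths of all squarefree $q$.
\item If $q$ has a divisor $q^{\delta}$ with $5/21<\delta<1/3$, then the Weyl exponent $1/3$ can be lowered. For $\delta=5/19$ we reach $25/76$.
\end{enumerate}
\end{abstract}
\maketitle

\section{Introduction}

Fix a Hecke eigenform $f$ for $SL(2,\Z)$, either a holomorphic cusp form or a Maass cusp form of weight zero, and write $\lambda_f(n)$ for its normalised eigenvalues. For a primitive character $\chi$ modulo $q$, the series
\[
L(f\otimes\chi,s)=\sum_{n=1}^\infty\frac{\lambda_f(n)\chi(n)}{n^s}\qquad(\Re s>1)
\]
continues to an entire function of conductor $q^2$. We are concerned with the size of its central value as $q$ grows. Convexity gives the exponent $1/2$, and the next two landmarks are the Burgess exponent $3/8$ and the Weyl exponent $1/3$. For characters of arbitrary order, the published proofs of the Weyl bound need a divisor of $q$ of size essentially $q^{1/3}$. Our main result replaces this single size by a whole range.

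\begin{theorem}\label{thm1}
Let $\chi$ be a primitive character of squarefree modulus $q$, and let $q_1\le q^{1/3}$ be a divisor of $q$. Then for every $\eps>0$,
\[
L\left(f\otimes\chi,\tfrac12\right)\ll_{f,\eps}q^{\eps}\left(q^{1/3}+q^{3/8}q_1^{-5/24}\right).
\]
In particular, if $q$ has a divisor in $[q^{1/5},q^{1/3}]$, then
\begin{equation}\label{weyl}
L\left(f\otimes\chi,\tfrac12\right)\ll_{f,\eps}q^{1/3+\eps}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
The Weyl bound \eqref{weyl} holds for every primitive character modulo $q$ in each of the following cases:
\begin{enumerate}
\item $q=P_1P_2$, where $P_1,P_2$ are primes with $P_1^2\le P_2\le P_1^4$;
\item $q$ is squarefree and has no prime factor larger than $q^{2/5}$.
\end{enumerate}
Among the squarefree integers, those with a divisor in $[q^{1/5},q^{1/3}]$ have lower density greater than $3/5$.
\end{corollary}

On most of this range the same method passes the Weyl barrier.

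\begin{theorem}\label{thm2}
With $\chi$, $q$ and $q_1$ as in Theorem \ref{thm1}, we have
\[
L\left(f\otimes\chi,\tfrac12\right)\ll_{f,\eps}q^{\eps}\left(q^{5/16}q_1^{1/16}+q^{3/8}q_1^{-7/40}\right).
\]
If $q_1=q^\delta$, the resulting exponent is less than $1/3$ for $5/21<\delta<1/3$, and it equals $25/76$ for $\delta=5/19$.
\end{theorem}

We now describe the earlier work. In degree one, Burgess \cite{Bu} proved $L(\frac12,\chi)\ll q^{3/16+\eps}$. The Weyl exponent $1/6$ was reached by Heath-Brown \cite{HB} when $q$ has a divisor near $q^{1/3}$, by Conrey and Iwaniec \cite{CI} for real characters, and by Petrow and Young \cite{PY1,PY2} in general. Mili\'cevi\'c \cite{Mi} went below $1/6$ for high powers of a prime. The recent proof of the Riemann hypothesis for Dirichlet $L$-functions (see \cite{Ba}) supersedes these bounds. It does not cover cusp forms, and we do not use it.

In degree two, the Weyl bound in the $t$-aspect is due to Good \cite{Go}. Holowinsky, Munshi, Sharma and Streipel \cite{HMSS} have lowered that exponent to $1/3-1/174$. In the $q$-aspect, convexity was broken by Duke, Friedlander and Iwaniec \cite{DFI}. Bykovski\u{\i} \cite{By} and Blomer and Harcos \cite{BH1} obtained $3/8$, and we know of no smaller exponent in print for arbitrary $\chi$. The cubic moment of \cite{CI,PY1,PY2} gives $1/3$, but it needs self-dual twists with non-negative central values. For a fixed $f$ of level one this forces $\chi$ to be real.

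For characters of higher order, progress has come from the shape of the modulus. Blomer and Mili\'cevi\'c \cite{BM} proved the bound $p^{7/6}q^{1/3+\eps}$ when $q$ is a power of an odd prime $p$. Our starting point is the following result.

\begin{theorem}[Munshi and Singh \cite{MS}]
Let $\chi$ be primitive modulo $q$. If $q=p^r$, then $L(f\otimes\chi,\frac12)\ll_{f,\eps}q^\eps p^{(r-\lfloor r/3\rfloor)/2}$, which is the Weyl bound when $3\mid r$. If $q$ is a product of two primes of size about $q^{1/2}$, then the Burgess bound holds.
\end{theorem}

Gao, Luo and Qi \cite{GLQ} proved a hybrid version of the first statement. For moduli $q=q_1q_2$ with two coprime factors, the work of Lin and Michel \cite{LM} leads to a bound of the shape $q_2^{1/2}+q_1^{1/2}q_2^{1/4}$. This has Weyl strength only for $q_1=q^{1/3+o(1)}$. Our argument gives the same bound without amplification. When $q_1$ is smaller than $q^{1/3}$, an amplifier restores the diagonal term but makes the off-diagonal term too large. The main point of this paper is to recover that loss.

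The amplification over forms on $\Gamma_0$ follows \cite{By,BH1} and Fouvry, Kowalski and Michel \cite{FKM1}. Taking the level to be a proper divisor of $q$ is the counterpart of the conductor lowering in \cite{MS}. We then bound the off-diagonal term by traces of powers of small matrices. This device comes from random matrix theory; for other arithmetic uses see \cite{HR,GM}. The complete sums are treated by the methods of Katz \cite{Ka}, in the form explained in \cite{FKM2}.

We have not reached the Weyl bound for all moduli. If $q$ is a prime, or a product of two primes larger than $q^{1/3}$, our theorems give only the exponent $3/8$.

\section{Sketch of the proof}

Fix $V\in C_c^\infty(\R)$ supported in $[1,2]$ with $\int V(y)\,dy/y=1$, and put
\begin{equation}\label{SN}
S(N)=\sum_{n=1}^\infty\frac{\lambda_f(n)\chi(n)}{\sqrt n}\,V\left(\frac nN\right).
\end{equation}
By Lemma \ref{reduction} below, it is enough to bound $S(N)$. In this sketch we take $N=q=q_1q_2$ and ignore common factors and powers of $q^\eps$. The target is $|S(N)|^2\ll q^{2/3}$.

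\medskip
{\bf Step 1: Amplification at level $q_2$.} The quantity $q^{1/2}S(N)$ is essentially a sum of values of an automorphic form at the points $(x+i)/q$, weighted by $\overline\chi(x)$. We view $f$ as a form on $\Gamma_0(q_2)$, insert an amplifier of length $L$, and remove $f$ by Cauchy's inequality. The diagonal contributes $q_2/L$ to $|S(N)|^2$. So we take $L=q^{1/3}/q_1$.

\medskip
{\bf Step 2: A sum over integer matrices.} The remaining terms correspond to solutions of $ad-bc=q_1^2r$, with $r$ of size $R=L^2$. The products $m=ad$ and $n=bc$ have size $X=q_1^2R=q^{2/3}$. After evaluating a character sum we meet
\[
\mathcal B=\sum_{m-n=q_1^2r}\alpha_m\beta_n\rho_r\,\cH(m,n).
\]
Here $\alpha$ and $\beta$ are divisor sums, $\rho$ comes from the amplifier, and $\cH$ is a bounded hypergeometric sum modulo $q_2$. The trivial bound $\mathcal B\ll XR$ contributes $q_1q_2^{1/2}L=q^{2/3}R^{1/4}$. We must therefore save $R^{1/4}$.

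\medskip
{\bf Step 3: Applying H\"older's inequality.} Since $m\equiv n \pmod{q_1^2}$, the sum $\mathcal B$ breaks into bilinear forms with about $R$ variables on each side. Their matrices $M_t$ are indexed by a position $t\ll X$. They all carry the same coefficients $\rho_r$, and depend on $t$ only through $\cH$. Passing to operator norms removes $\alpha$ and $\beta$. This leaves $t$ as a free variable of length $X$.

\medskip
{\bf Step 4: Traces.} We bound $\|M_t\|^4$ by $\tr(M_tM_t^*)^2$, which is a sum over closed walks of length four. The walks that retrace their steps make up a proportion $1/R$. For the others, completing the sum over $t$ saves $X/q_2^{1/2}$. This is at least $R$ exactly when $q_1\ge q^{1/5}$, and Theorem \ref{thm1} follows. Among walks of length six, those that retrace their steps make up a proportion $1/R^2$. This allows a saving of up to $R^{1/3}$ and leads to Theorem \ref{thm2}.

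\section{Preliminaries}

Implied constants may depend on $f$, on $\eps$, and on the integer $j$ introduced below. The value of $\eps$ may change from line to line. We write $e(x)=e^{2\pi ix}$, and $\tau(n)$ for the divisor function. Since $q$ is squarefree, $\chi=\prod_{p\mid q}\chi_p$ with each $\chi_p$ non-trivial modulo $p$. For $s\mid q$ we put $\chi_s=\prod_{p\mid s}\chi_p$.

\subsection{Cusp forms}

Let $G$ be the group of real $2\times2$ matrices of positive determinant, modulo scalars. Let $\pi\subset L^2(PSL(2,\Z)\backslash G)$ be the representation generated by $f$.

\begin{lemma}\label{vector}
There is a smooth vector $\phi\in\pi$ such that
\[
\phi\begin{pmatrix}y&x\\0&1\end{pmatrix}=\sum_{n=1}^\infty\frac{\lambda_f(n)}{\sqrt n}V(ny)e(nx)\qquad(x\in\R,\ y>0).
\]
It is a finite sum of functions $g\mapsto\int_G\phi_0(gh)\omega(h)\,dh$, where $\phi_0\in\pi$ is smooth and $\omega\in C_c^\infty(G)$.
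\end{lemma}

\begin{proof}
The first statement holds because the Kirillov model of $\pi$ contains $C_c^\infty(0,\infty)$; see \cite[Section 2]{BH2}. The second is the theorem of Dixmier and Malliavin \cite{DM}, which gives such a decomposition for every smooth vector.
\end{proof}

\begin{lemma}\label{amp}
For large $L$ we have $\sum_{L<\ell\le2L}|\lambda_f(\ell)|\gg L^{1-\eps}$, where $\ell$ runs over primes.
\end{lemma}

\begin{proof}
The prime number theorem for $f\times f$ (see \cite{LY}) gives $\sum_\ell\lambda_f(\ell)^2\gg L/\log L$. Rankin--Selberg theory for the symmetric square lift \cite{GJ} gives $\sum_\ell\lambda_f(\ell)^4\ll L^{1+\eps}$. Now apply H\"older's inequality.
\end{proof}

\subsection{Hecke operators}

Let $\Gamma_0$ be the image of $\Gamma_0(q_2)$ in $G$, and let $\langle\,,\rangle$ be the inner product on $\Gamma_0\backslash G$ for a fixed Haar measure on $G$. For $(r,q_2)=1$, let $M(r)$ be the set of integer matrices of determinant $r$ whose lower left entry is divisible by $q_2$. Put
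\[
T_r\Phi(g)=\frac1{\sqrt r}\sum_{\gamma\in\Gamma_0(q_2)\backslash M(r)}\Phi(\gamma g).
\]
These operators are self-adjoint, and $T_r$ acts on $\pi$ by the real number $\lambda_f(r)$. For primes $\ell,\ell'\nmid q_2$ we have
\begin{equation}\label{hecke}
T_\ell T_{\ell'}=T_{\ell\ell'}+\mathbf 1_{\ell=\ell'}T_1.
\end{equation}

\subsection{Some lemmas}

We first pass from the central value to the sums \eqref{SN}.

\begin{lemma}\label{reduction}
We have
\[
L\left(f\otimes\chi,\tfrac12\right)\ll q^{1/4+\eps}+q^\eps\sup_{q^{1/2}\le N\le q^{3/2}}|S(N)|.
\]
\end{lemma}

\begin{proof}
Let $\widetilde V(z)=\int V(y)y^{z}\,dy/y$. For $\Re z>1/2$,
\[
\int_0^\infty S(N)N^{-z}\frac{dN}N=\widetilde V(z)L\left(f\otimes\chi,\tfrac12+z\right).
\]
Invert this, move the contour to $\Re z=-1/2$, and use the convexity bound there. This gives $S(N)\ll q^{1+\eps}N^{-1/2}$. Also $S(N)=0$ for $N<1/2$, and $S(N)\ll N^{1/2}$ by the Rankin--Selberg bound. Hence the identity remains valid at $z=0$, where $\widetilde V(0)=1$. The ranges $N\le q^{1/2}$ and $N\ge q^{3/2}$ contribute $O(q^{1/4+\eps})$.
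\end{proof}

For a prime $p\mid q$ and $z\in\F_p\setminus\{0,1\}$, define
\begin{equation}\label{Hp}
H_p(z)=\frac1{\sqrt p}\sum_{z_1z_2=z}\chi_p(1-z_1)\overline\chi_p(1-z_2).
\end{equation}
Exchanging $z_1$ and $z_2$ shows that $H_p(z)$ is real.

\begin{lemma}[Katz]\label{katz}
Up to sign, $H_p$ is the trace function of a lisse sheaf $\mathcal F$ of rank two on $\mathbb P^1\setminus\{0,1,\infty\}$ over $\F_p$, which is pure of weight zero and tamely ramified. Its local monodromy is non-scalar at each of $0,1,\infty$, and the identity component of its geometric monodromy group is $SL_2$. In particular $|H_p(z)|\le2$.
\end{lemma}

\begin{proof}
Substituting $x_i=z_iy_i$ and evaluating two Gauss sums, we find
\[
\sum_{\substack{x_1,x_2,y_1,y_2\in\F_p^\times\\ x_1x_2=zy_1y_2}}\overline\chi_p(y_1)\chi_p(y_2)\,e\left(\frac{x_1+x_2-y_1-y_2}p\right)=\chi_p(-1)\,p^{3/2}H_p(z).
\]
The left side is the hypergeometric sum attached to the disjoint pairs of characters $(1,1)$ and $(\chi_p,\overline\chi_p)$. By \cite[Theorem 8.4.2]{Ka}, the corresponding sheaf is lisse of rank two outside $\{0,1,\infty\}$, tame, and pure of weight three. We normalise it to have weight zero.

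The same theorem describes the local monodromy. At $0$ it is a unipotent Jordan block of size two, and at $1$ it is a pseudoreflection. At $\infty$ it is a sum of two distinct characters if $\chi_p^2\ne1$, and a character times a Jordan block of size two if $\chi_p^2=1$. None of these is scalar. Finally, the identity component of the geometric monodromy group is semisimple by \cite{De}, and it contains a non-trivial unipotent element. So it is $SL_2$.
\end{proof}

\begin{lemma}\label{products}
Let $u_h,v_h\in\F_p$ with $u_h\ne v_h$, for $1\le h\le n$. Suppose that $\{u_h,v_h\}\neq\{u_1,v_1\}$ for every $h\ge2$. Then for all $\nu\in\F_p$,
\[
\sum_{t}\ \prod_{h=1}^nH_p\left(\frac{t+v_h}{t+u_h}\right)e\left(\frac{\nu t}p\right)\ll_n\sqrt p,
\]
where $t$ runs over the elements of $\F_p$ other than the $-u_h$ and $-v_h$.
\end{lemma}

\begin{proof}
Let $\mathcal F_h$ be the pullback of $\mathcal F$ by $t\mapsto(t+v_h)/(t+u_h)$. Up to sign, the summand is the trace function of $\mathcal F_1\otimes\dots\otimes\mathcal F_n\otimes\mathcal L_\nu$, where $\mathcal L_\nu$ is an Artin--Schreier sheaf. The rank, the number of singularities and the Swan conductors of this product are bounded in terms of $n$. By Deligne's theorem \cite{De} (see \cite[Proposition 1.1]{FKM2}), it suffices to show that it has no geometric coinvariants.

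If $\nu\ne0$, the wild inertia group at $\infty$ acts by a non-trivial scalar character, because the $\mathcal F_h$ are tame. So there are no coinvariants.

Let $\nu=0$. Call two of the $\mathcal F_h$ equivalent if they are geometrically isomorphic up to a rank one twist. The points where $\mathcal F_h$ has non-scalar local monodromy are exactly $-u_h,-v_h,\infty$, and a twist does not change this set. Hence $\mathcal F_1$ is alone in its class. A rank two sheaf is a twist of its dual, so the Goursat--Kolchin--Ribet criterion \cite[Proposition 1.8.2]{Ka} applies. It shows that the identity component of the geometric monodromy group of $\bigoplus_h\mathcal F_h$ is a product of copies of $SL_2$, one for each class. Some element therefore acts as $-1$ on $\mathcal F_1$ and trivially on all other $\mathcal F_h$. It acts as $-1$ on the tensor product, so again there are no coinvariants.
\end{proof}

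\section{Proof of Theorem \ref{thm1}}

Both theorems follow from the next estimate.

\begin{proposition}\label{prop}
Let $q=q_1q_2$ be squarefree and let $j\ge2$ be an integer. Suppose that $1\le L\le q_2^{1/2}/q_1$ and $q^{1/2}\le N\le q^{3/2}$. Then
\[
|S(N)|^2\ll q^\eps\left(\frac{q_2}L+q_1q_2^{\frac12}L^{\frac1j}+q_1^{1-\frac1j}q_2^{\frac12+\frac1{4j}}L^{1-\frac1j}\right).
\]
\end{proposition}

The hypotheses of the proposition are in force until the end of Section \ref{ampsec}. Note that they imply $q_1^2\le q_2$.

\subsection{A Poincar\'e series of level $q_2$}

Put $Y=q/N$, so that $q^{-1/2}\le Y\le q^{1/2}$, and let
\[
g_x=\begin{pmatrix}Y&x\\0&q\end{pmatrix}\qquad(1\le x\le q).
\]
Since $\chi$ is primitive, Lemma \ref{vector} gives
\[
q^{1/2}|S(N)|=\Big|\sum_{x=1}^q\overline\chi(x)\phi(g_x)\Big|.
\]
For a pair $(\phi_0,\omega)$ as in that lemma, define
\[
\psi(g)=\sum_{x=1}^q\chi(x)\overline{\omega(g_x^{-1}g)},\qquad\Psi(g)=\sum_{\gamma\in\Gamma_0}\psi(\gamma g).
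\]
Unfolding gives $\langle\phi_0,\Psi\rangle=\sum_x\overline\chi(x)\int_G\phi_0(g_xh)\omega(h)\,dh$. There are only finitely many pairs $(\phi_0,\omega)$, and they do not depend on $q$. So for one of them,
\begin{equation}\label{period}
q\,|S(N)|^2\ll|\langle\phi_0,\Psi\rangle|^2.
\end{equation}
Since $\phi_0$ has level one, we also have
\begin{equation}\label{norm}
\langle\phi_0,\phi_0\rangle\ll[SL(2,\Z):\Gamma_0(q_2)]\ll q_2^{1+\eps}.
\end{equation}

To amplify \eqref{period} we need to understand $\langle T_r\Psi,\Psi\rangle$ for $(r,q)=1$. Unfolding again, we get
\begin{equation}\label{unfold}
\langle T_r\Psi,\Psi\rangle=\frac1{2\sqrt r}\sum_{x,x'=1}^q\overline\chi(x)\chi(x')\sum_{\gamma\in M(r)}\Omega(g_{x'}^{-1}\gamma g_x),
\end{equation}
where $\Omega(g)=\int_G\overline{\omega(gh)}\,\omega(h)\,dh$ is a fixed function in $C_c^\infty(G)$.

\subsection{The sum over integer matrices}

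Let $\xi=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be an integer matrix. For a prime $p\mid q$ not dividing $\det\xi$, put
\begin{equation}\label{Cp}
\mathcal C_p(\xi)=\sum_{x\in\F_p^\times}\chi_p(a-bx^{-1})\,\overline\chi_p(d-cx).
\end{equation}
For $s\mid q$ coprime to $\det\xi$, put $\mathcal C_s(\xi)=\prod_{p\mid s}\mathcal C_p(\xi)$.

\begin{lemma}\label{matrices}
For $(r,q)=1$ we have
\begin{equation}\label{geom}
\langle T_r\Psi,\Psi\rangle=\frac1{2\sqrt r}\sum_{uv=q_1}\ \sum_{ad-bc=v^2r}\chi_v(-a)\overline\chi_v(d)\,\mathcal C_{uq_2}(\xi)\,\Omega\begin{pmatrix}a&b/Y\\cY&d\end{pmatrix}.
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{unfold} write $q_1g_{x'}^{-1}\gamma g_x=\left(\begin{smallmatrix}a&b/Y\\cY&d\end{smallmatrix}\right)$. Solving for $\gamma$, we get
\[
\gamma=\begin{pmatrix}(a+cx')/q_1&(b+dx'-ax-cxx')/(qq_1)\\ q_2c&(d-cx)/q_1\end{pmatrix}.
\]
Thus $\gamma\in M(r)$ if and only if $\xi$ is an integer matrix of determinant $q_1^2r$ and
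\begin{equation}\label{congr}
a+cx'\equiv d-cx\equiv0\pmod{q_1},\qquad b+dx'-ax-cxx'\equiv0\pmod{qq_1}.
\end{equation}
Fix $\xi$. Given the first two congruences, the $p$-part of the third depends only on $x,x'$ modulo $p$. So the sum of $\overline\chi(x)\chi(x')$ over the solutions of \eqref{congr} is a product of local factors, one for each $p\mid q$. There are three cases.

If $p\mid q_2$, the condition is $x'(d-cx)\equiv ax-b\pmod p$. Since $p\nmid\det\xi$, it has no solution with $d\equiv cx$. The local factor is $\mathcal C_p(\xi)$.

If $p\mid q_1$ and $p\nmid c$, the first two congruences give $x\equiv d/c$ and $x'\equiv-a/c \pmod p$. The third then holds modulo $p^2$, because
\[
c(b+dx'-ax-cxx')=(a+cx')(d-cx)-\det\xi.
\]
The local factor is $\chi_p(-a)\overline\chi_p(d)$.

If $p\mid q_1$ and $p\mid c$, then \eqref{congr} forces $p$ to divide $a,d$ and $b$. The third congruence becomes the condition of the first case for $\xi/p$. The local factor is $\mathcal C_p(\xi/p)$.

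Now put $u=(c,q_1)$ and $v=q_1/u$, and divide $\xi$ by $u$. The local factors are unchanged when a matrix is multiplied by a unit. We obtain \eqref{geom} with the extra condition $(c,v)=1$. This may be dropped, since the summand vanishes unless $(ad,v)=1$, and $bc\equiv ad\pmod v$.
\end{proof}

\subsection{Evaluation of the character sum}

\begin{lemma}\label{local}
Let $p\mid q$ and $p\nmid\det\xi$.
\begin{enumerate}
\item If $p\nmid abcd$, then $\mathcal C_p(\xi)=\sqrt p\,\chi_p(a)\overline\chi_p(d)H_p(bc/(ad))$.
\item If $p\mid bc$, then $\mathcal C_p(\xi)=\kappa\,\chi_p(a)\overline\chi_p(d)$. Here $\kappa=p-1$ if $p$ divides both $b$ and $c$, and $\kappa=-1$ otherwise.
\item If $p\mid ad$, then with $J=\sum_z\chi_p(z)\chi_p(1-z)$,
\[
\mathcal C_p(\xi)=\begin{cases}\overline J\,\overline\chi_p(d)^2\chi_p(-bc)&\text{if }p\mid a,\ p\nmid d,\\
J\,\chi_p(a)^2\overline\chi_p(-bc)&\text{if }p\nmid a,\ p\mid d,\\
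\chi_p(b)\overline\chi_p(c)\sum_{x\ne0}\overline\chi_p(x)^2&\text{if }p\mid a,\ p\mid d.\end{cases}
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), put $z_1=b/(ax)$ and $z_2=cx/d$ in \eqref{Cp}. Part (2) follows from the orthogonality of characters. In the first two cases of (3), put $z=cx/d$ and $z=b/(ax)$ respectively. The last case is immediate.
\end{proof}

Since $|J|\le\sqrt p$, the lemma has the following consequence. Prescribe which entries of $\xi$ are divisible by $p$, and suppose there are $e\ge1$ of them. Then $\mathcal C_p(\xi)$ is the product of a constant of modulus at most $p^{e/2}$, a function of $(a,d)$, and a function of $(b,c)$. Both functions are bounded by $1$.

\subsection{Applying H\"older's inequality}

For $s\mid q$ define
\[
\cH_s(m,n)=\prod_{p\mid s}H_p(n/m)\quad\text{if }(mn(m-n),s)=1,
\]
and $\cH_s(m,n)=0$ otherwise. This function is real and bounded by $\tau(s)$. The next lemma is the source of all our savings.

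\begin{lemma}\label{bilinear}
Let $s\mid q$, let $k\ge1$ be coprime to $s$, and let $R\ge1$ and $X\ge kR$. Let $\alpha_m,\beta_n$ be supported on $|m|,|n|\le X$. Let $\rho_r$ be supported on $1\le r\le R$, with $|\rho_r|\le1$. Put
\[
\mathcal B=\sum_{m-n=kr}\alpha_m\beta_n\rho_r\,\cH_s(m,n),\qquad\|\alpha\|_3=\Big(\frac1X\sum_m|\alpha_m|^3\Big)^{1/3}.
\]
Then for every integer $j\ge2$,
\[
\mathcal B\ll s^\eps XR\,\|\alpha\|_3\|\beta\|_3\left(\frac1{R^{j-1}}+\frac{\sqrt s}X+\frac1{\sqrt s}\right)^{1/(2j)}.
\]
\end{lemma}

\begin{proof}
We may assume that $R$ is an integer. For $t\in\Z$, let $M_t$ be the matrix with entries
\[
M_t(i,i')=\rho_{i-i'}\,\cH_s(t+ki,t+ki')\qquad(1\le i\le2R,\ 1\le i'\le R).
\]
A pair $(m,n)$ with $m-n=kr$ and $1\le r\le R$ can be written as $(t+ki,t+ki')$ in exactly $R$ ways, one for each $i'$. If $|n|\le X$, then $|t|\le2X$. Hence
\[
R|\mathcal B|\le\sum_{|t|\le2X}A_tB_t\|M_t\|,
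\]
where $\|M_t\|$ is the operator norm and
\[
A_t^2=\sum_{i\le2R}|\alpha_{t+ki}|^2,\qquad B_t^2=\sum_{i'\le R}|\beta_{t+ki'}|^2.
\]
We have $A_t^3\le(2R)^{1/2}\sum_i|\alpha_{t+ki}|^3$, so $\sum_tA_t^3\le(2R)^{3/2}X\|\alpha\|_3^3$. The same holds for $B_t$ and $\beta$. Apply H\"older's inequality with exponents $3,3,3$, and then use $2j>3$ and $\|M_t\|^{2j}\le\tr(M_tM_t^*)^j$. This gives
\[
\mathcal B\ll X\|\alpha\|_3\|\beta\|_3\Big(\frac1X\sum_{|t|\le2X}\tr(M_tM_t^*)^j\Big)^{1/(2j)}.
\]
The result now follows from Lemma \ref{trace}.
\end{proof}

\subsection{Estimating the traces}

\begin{lemma}\label{trace}
With the notation above,
\[
\sum_{|t|\le2X}\tr(M_tM_t^*)^j\ll s^\eps\left(XR^{j+1}+R^{2j}\Big(\sqrt s+\frac X{\sqrt s}\Big)\right).
\]
\end{lemma}

\begin{proof}
Expand the trace as a sum over tuples $\mathbf i=(i_1,\dots,i_{2j})$ of integers in $[1,2R]$, which are alternately row and column indices. Put $i_{2j+1}=i_1$. The coefficients $\rho$ do not depend on $t$. So the left side is at most $\sum_{\mathbf i}|\sum_{|t|\le2X}K_{\mathbf i}(t)|$, where
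\[
K_{\mathbf i}(t)=\prod_{h\text{ odd}}\cH_s(t+ki_h,t+ki_{h+1})\prod_{h\text{ even}}\cH_s(t+ki_{h+1},t+ki_h).
\]
We may assume that $(i_h-i_{h+1},s)=1$ for all $h$, since otherwise $K_{\mathbf i}=0$. Call the sets $\{i_h,i_{h+1}\}$, $1\le h\le2j$, the edges of $\mathbf i$.

Suppose first that every edge occurs at least twice. Then the edges form a connected graph with at most $j$ distinct edges, and hence at most $j+1$ vertices. There are $O(R^{j+1})$ such tuples, and together they contribute $O(s^\eps XR^{j+1})$.

Now suppose that some edge occurs exactly once. The argument below does not distinguish rows from columns, so we may take this edge to be $\{i_1,i_2\}$. For $2\le h\le2j$ put
\[
E_h=(i_h-i_1,\ i_{h+1}-i_2,\ s)\,(i_h-i_2,\ i_{h+1}-i_1,\ s),\qquad E=\prod_{h=2}^{2j}E_h.
\]
If $p\mid s$ and $p\nmid E$, then no other edge is congruent to $\{i_1,i_2\}$ modulo $p$. Since $p\nmid k$, Lemma \ref{products} applies to the $p$-part of $K_{\mathbf i}$. At the primes dividing $E$ we use $|H_p|\le2$. By the Chinese remainder theorem, for every $\nu$,
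\[
\sum_{t\bmod s}K_{\mathbf i}(t)\,e\left(\frac{\nu t}s\right)\ll s^{1/2+\eps}E^{1/2}.
\]
Completing the sum over $t$, we obtain
\[
\sum_{|t|\le2X}K_{\mathbf i}(t)\ll s^\eps\Big(\sqrt s+\frac X{\sqrt s}\Big)E^{1/2}.
\]

It remains to show that, for fixed $i_1,i_2$, the sum of $E^{1/2}$ over $i_3,\dots,i_{2j}$ is $O(s^\eps R^{2j-2})$. We use
\begin{equation}\label{parity}
E^{1/2}\le\prod_{h\text{ even}}E_h+\prod_{h\ge3\text{ odd}}E_h.
\end{equation}
Since $(i_1-i_2,s)=1$, we have $E_2=(i_3-i_1,s)$ and $E_{2j}=(i_{2j}-i_2,s)$. Here $i_3\ne i_1$ and $i_{2j}\ne i_2$, so
\[
\sum_{i_3}E_2\ll\tau(s)R,\qquad\sum_{i_{2j}}E_{2j}\ll\tau(s)R.
\]
For $3\le h\le2j-1$, the pair $(i_h,i_{h+1})$ differs from both $(i_1,i_2)$ and $(i_2,i_1)$. Each of the two factors of $E_h$ is therefore at most $2R$, and Cauchy's inequality gives
\[
\sum_{i_h,i_{h+1}}E_h\le\sum_{\substack{e\mid s\\ e\le2R}}e^2\Big(\frac{2R}e+1\Big)^2\ll\tau(s)R^2.
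\]
In each product in \eqref{parity}, every one of the variables $i_3,\dots,i_{2j}$ occurs in exactly one factor. Multiplying these bounds proves the claim.
\end{proof}

\subsection{Separation of variables}

\begin{lemma}\label{moment}
Let $1\le R\le q_2/q_1^2$. Let $\rho_r$ be supported on the integers $R\le r\le4R$ coprime to $q$, with $|\rho_r|\le2$. Then
\[
\sum_r\rho_r\langle T_r\Psi,\Psi\rangle\ll q^\eps\left(qR^{1/2}+q_1^2q_2^{1/2}R^{3/2}\,\Theta\right),\qquad\Theta=\left(\frac1{R^{j-1}}+\frac{q_2^{1/2}}{q_1^2R}\right)^{1/(2j)}.
\]
\end{lemma}

\begin{proof}
We use \eqref{geom} and fix the factorisation $q_1=uv$. Put $Z=vR^{1/2}$. As $\Omega$ has compact support, there is a constant $C\ge2$ such that only the matrices with
\begin{equation}\label{box}
|a|,|d|\le CZ,\qquad|b|\le CZY,\qquad|c|\le CZ/Y
\end{equation}
contribute.

\medskip
\emph{The terms with $abcd=0$.} In a non-zero term, both $ad$ and $bc$ are coprime to $v$. So these terms occur only for $v=1$. If $c=0$, then $ad=r$ and $|\mathcal C_q(\xi)|\le(b,q)$ by Lemma \ref{local}(2). Since $b\ll R^{1/2}Y\ll q$, the sum over $a,b,d$ is $O(q^{1+\eps})$. The case $b=0$ is the same, because $Y\ge q^{-1/2}$. If $a=0$, then $bc=-r$ and $|\mathcal C_q(\xi)|\le q^{1/2}(d,q)^{1/2}$ by Lemma \ref{local}(3). Since $d\ll q^{1/2}$, the sum over $b,c,d$ is again $O(q^{1+\eps})$. The case $d=0$ is the same. Summing over $r$ with the weight $r^{-1/2}$, we find that these terms contribute $O(q^{1+\eps}R^{1/2})$.

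\medskip
\emph{The terms with $abcd\ne0$.} Choose $U\in C_c^\infty(0,\infty)$ equal to $1$ on $[1,4]$. Then $g\mapsto\Omega(g)U(\det g)$ is a fixed smooth function of compact support on the space $\R^4$ of real matrices. The weight in \eqref{geom} is its value at $(a/Z,\ b/(YZ),\ cY/Z,\ d/Z)$. We keep the restrictions \eqref{box} and apply Fourier inversion on $\R^4$. At a bounded cost, this replaces the weight by a product of four unimodular factors, one depending on each of $a,b,c,d$.

Put $s_0=uq_2$. At a cost of $O(q^\eps)$, we fix the values
\[
e_a=(a,s_0),\quad e_b=(b,s_0),\quad e_c=(c,s_0),\quad e_d=(d,s_0).
\]
Let $e_1=[e_a,e_d]$ and $e_2=[e_b,e_c]$. We may assume that these are coprime, since $(v^2r,s_0)=1$. Put $s=s_0/(e_1e_2)$. By Lemma \ref{local} and the remark after it,
\[
\mathcal C_{s_0}(\xi)=s_0^{1/2}(e_a,e_d)^{1/2}(e_b,e_c)^{1/2}\,A(a,d)\,B(b,c)\,\cH_s(ad,bc),
\]
with functions $A$ and $B$ bounded by $1$.

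Now collect the terms according to $m=ad$ and $n=bc$. The contribution becomes $s_0^{1/2}R^{-1/2}\mathcal B$, where $\mathcal B$ is as in Lemma \ref{bilinear} with
\[
k=v^2,\qquad X=C^2v^2R,
\]
and with $4R$ in place of $R$. The sequence $\alpha_m$ is supported on the non-zero multiples of $e_ae_d=e_1(e_a,e_d)$, and $\alpha_m\ll q^\eps(e_a,e_d)^{1/2}$. Hence
\[
\|\alpha\|_3^3\ll q^\eps\,\frac{(e_a,e_d)^{1/2}}{e_1}\le q^\eps e_1^{-1/2},
\]
and likewise $\|\beta\|_3^3\ll q^\eps e_2^{-1/2}$. Moreover, since $q_1^2R\le q_2$,
\[
\frac{\sqrt s}X\le u^{5/2}\frac{q_2^{1/2}}{q_1^2R},\qquad\frac1{\sqrt s}\le\frac{(e_1e_2)^{1/2}}{q_2^{1/2}}\le(e_1e_2)^{1/2}\frac{q_2^{1/2}}{q_1^2R}.
\]
As $j\ge2$, Lemma \ref{bilinear} gives
\[
\mathcal B\ll q^\eps\,v^2R^2\,(e_1e_2)^{-1/6}\,u^{5/8}(e_1e_2)^{1/8}\,\Theta.
\]
Therefore $s_0^{1/2}R^{-1/2}\mathcal B\ll q^\eps u^{-7/8}q_1^2q_2^{1/2}R^{3/2}\Theta$, which proves the lemma.
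\end{proof}

\subsection{Applying the amplifier}\label{ampsec}

Take $R=1$ in Lemma \ref{moment}. Then $\Theta\le1+q_2^{1/2}/q_1^2$. Since $q_1^2\le q_2$, we obtain
\begin{equation}\label{one}
\langle\Psi,\Psi\rangle\ll q^\eps\left(q+q_1^2q_2^{1/2}+q_2\right)\ll q^{1+\eps}.
\end{equation}
Together with \eqref{period}, \eqref{norm} and Cauchy's inequality, this gives $|S(N)|^2\ll q^\eps q_2$. That proves Proposition \ref{prop} when $L\le q^\eps$. So we may assume that $L>q^\eps$ and that $q$ is large.

Let $\mathcal P$ be the set of primes $L<\ell\le2L$ not dividing $q$. Choose $\sigma_\ell=\pm1$ with $\sigma_\ell\lambda_f(\ell)=|\lambda_f(\ell)|$, and put
\[
\mathcal A=\sum_{\ell\in\mathcal P}\sigma_\ell T_\ell.
\]
Then $\mathcal A\phi_0=\Lambda\phi_0$, where $\Lambda=\sum_{\ell\in\mathcal P}|\lambda_f(\ell)|$. We have omitted only $O(\log q)$ primes, and $\lambda_f(\ell)\ll\ell^{1/2}$. So $\Lambda\gg L^{1-\eps}$ by Lemma \ref{amp}.

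The operator $\mathcal A$ is self-adjoint, and Cauchy's inequality gives
\[
\Lambda^2|\langle\phi_0,\Psi\rangle|^2=|\langle\phi_0,\mathcal A\Psi\rangle|^2\ll q_2^{1+\eps}\langle\mathcal A^2\Psi,\Psi\rangle.
\]
By \eqref{hecke}, $\mathcal A^2=|\mathcal P|\,T_1+\sum_r\rho_rT_r$, where $\rho_r$ satisfies the hypotheses of Lemma \ref{moment} with $R=L^2$. That lemma and \eqref{one} give
\[
\langle\mathcal A^2\Psi,\Psi\rangle\ll q^\eps\left(qL+q_1^2q_2^{1/2}L^3\,\Theta\right).
\]
Inserting this in \eqref{period}, we conclude that
\[
|S(N)|^2\ll q^\eps\left(\frac{q_2}L+q_1q_2^{1/2}L\Big(\frac1{L^{2j-2}}+\frac{q_2^{1/2}}{q_1^2L^2}\Big)^{1/(2j)}\right).
\]
Proposition \ref{prop} follows. \qed

\subsection{Choice of parameters}

Let $q_1\le q^{1/3}$ and $q_2=q/q_1$. Put
\[
D=\max\left(q^{2/3},\ q^{3/4}q_1^{-5/12}\right),\qquad L=q_2/D.
\]
Since $q_1\le q^{1/3}$, we have $(qq_1)^{1/2}\le D\le q_2$. This is the condition $1\le L\le q_2^{1/2}/q_1$. Proposition \ref{prop} with $j=2$ gives
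\[
|S(N)|^2\ll q^\eps\left(D+\frac q{D^{1/2}}+\frac{q^{9/8}q_1^{-5/8}}{D^{1/2}}\right)\ll q^\eps D.
\]
By Lemma \ref{reduction}, this proves the first bound of Theorem \ref{thm1}. If $q_1\ge q^{1/5}$, then $D=q^{2/3}$ and we obtain \eqref{weyl}. \qed

\subsection{Proof of Corollary \ref{cor}}

For (1), take $q_1=P_1$. For the rest, suppose that the squarefree integer $q>1$ has no divisor in $[q^{1/5},q^{1/3}]$. Call $\log d/\log q$ the size of a divisor $d$. Every prime factor of $q$ is then \emph{small} (size at most $2/15$), \emph{medium} (size in $(2/15,1/5)$) or \emph{large} (size above $1/3$).

Multiplying a divisor of size less than $1/5$ by a further small prime gives a size less than $1/3$, and hence again less than $1/5$. So all the small primes, together with at most one medium prime, have total size less than $1/5$. Any two medium primes have total size above $1/5$, and hence above $1/3$. Let $k$ be the number of medium primes, and let $\sigma$ be the total size of the primes that are not large. It follows that
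\begin{equation}\label{sigma}
\sigma<\tfrac15\ \text{ if }k\le1,\qquad\tfrac k6<\sigma<\tfrac k5\ \text{ if }k\ge2.
\end{equation}
If no prime factor exceeds $q^{2/5}$, then $\sigma=1$, $\sigma\in[\frac35,\frac23)$ or $\sigma\in[\frac15,\frac13)$, according as there are zero, one or two large primes. Each case contradicts \eqref{sigma}. This proves (2).

By \eqref{sigma}, a squarefree $q$ with no divisor in $[q^{1/5},q^{1/3}]$ has one of the following:
\begin{enumerate}
\item[(a)] a prime factor of size $x>4/5$;
\item[(b)] two prime factors of sizes $x>x'>1/3$ with $x+x'>4/5$;
\item[(c)] two prime factors of sizes $1/5>x>x'$ with $x+x'>1/3$.
\end{enumerate}
By Mertens' theorem, the upper density of each event among the squarefree integers is at most the integral of $dx/x$, or of $dx\,dx'/(xx')$, over the corresponding region with total size at most $1$. For (a) this is $\log(5/4)<0.224$. For (b) it is
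\[
\int_{4/5}^1\frac{\log(3z-1)}z\,dz\le\frac15\cdot\frac{\log1.7}{0.9}<0.118,
\]
by the concavity of the integrand. For (c) the region is a triangle of area $1/900$ on which $xx'\ge2/75$, so the integral is at most $1/24<0.042$. The total is less than $2/5$. \qed

\section{Proof of Theorem \ref{thm2}}

Again let $q_1\le q^{1/3}$ and $q_2=q/q_1$. This time we use walks of length six. Proposition \ref{prop} with $j=3$ reads
\[
|S(N)|^2\ll q^\eps\left(\frac{q_2}L+q_1q_2^{1/2}L^{1/3}+q_1^{2/3}q_2^{7/12}L^{2/3}\right).
\]
We choose
\[
D=\max\left(q^{5/8}q_1^{1/8},\ q^{3/4}q_1^{-7/20}\right),\qquad L=q_2/D.
\]
As before, $q_1\le q^{1/3}$ gives $(qq_1)^{1/2}\le D\le q_2$, so this value of $L$ is admissible. We obtain
\[
|S(N)|^2\ll q^\eps\left(D+\frac{q^{5/6}q_1^{1/6}}{D^{1/3}}+\frac{q^{5/4}q_1^{-7/12}}{D^{2/3}}\right)\ll q^\eps D,
\]
and Lemma \ref{reduction} gives the stated bound.

For $q_1=q^\delta$ the exponent is
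\[
\max\left(\frac{5+\delta}{16},\ \frac38-\frac{7\delta}{40}\right).
\]
The first entry is less than $1/3$ for $\delta<1/3$, and the second is less than $1/3$ for $\delta>5/21$. Both equal $25/76$ at $\delta=5/19$. \qed

\end{document}
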